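# Desingularizing Calabi–Yau conifolds in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We glue asymptotically conical Calabi–Yau manifolds into a compact Calabi–Yau $n$-fold with conical singularities, for every $n\ge3$. If the holomorphic volume forms of the inserted pieces approach the cone at rate $-n$, the gluing is possible if and only if two cohomology classes on the links extend. The metrics may decay at any negative rate. No global smoothing or resolution is assumed to exist. The main tool is an analogue for $SU(n)$ of Joyce's existence theorems for $G_2$ and $Spin(7)$.

## 1. Introduction

### Setting

Throughout, $n\ge3$. A *structure* on a $2n$-manifold is a pair $(\omega,\Omega)$, where $\omega$ is a nondegenerate real 2-form and $\Omega$ is a nowhere zero $(n,0)$-form for an $\omega$-compatible almost complex structure $J$. It is *Calabi–Yau* if $d\omega=0$, $d\Omega=0$ and $|\Omega|=1$. Then $J$ is integrable and the metric is Ricci-flat Kähler.

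A *Calabi–Yau cone* is $V=(0,\infty)\times\Gamma$, with $\Gamma$ closed and connected, carrying a Calabi–Yau structure with metric $dr^2+r^2g_\Gamma$ and with $\omega_V,\Omega_V$ homogeneous of degrees $2,n$. We write $T=O(r^a)$ if $|\nabla^jT|\le C_jr^{a-j}$ for all $j$. We write $T=O(r^{a+})$ if $T=O(r^{a+\delta})$ for all $\delta>0$.

We fix the following data.

* $X$ is the regular part of a compact Calabi–Yau $n$-fold with conical singularities. That is, $X$ is a connected Calabi–Yau manifold consisting of a compact set and finitely many ends $\{r<r_0\}\subset V_i$, on which $(\omega_X,\Omega_X)=(\omega_{V_i},\Omega_{V_i})+O(r^\nu)$ with $\nu>0$.
* $Y_i$ is a connected Calabi–Yau manifold consisting of a compact set and an end $\{r>r_1\}\subset V_i$, on which $(\omega_{Y_i},\Omega_{Y_i})=(\omega_{V_i},\Omega_{V_i})+O(r^\lambda)$ with $\lambda<0$.

Extend $r$ to smooth positive functions on $X$ and $Y_i$. For small $t$, glue $\{r\ge t^{1/2}\}\subset X$ to the sets $\{r\le t^{-1/2}\}\subset Y_i$ by dilation, obtaining a closed manifold $M_t$. The *reference structure* $(\omega^0_t,\Omega^0_t)$ is $(\omega_X,\Omega_X)$ on the first piece and $(t^2\omega_{Y_i},t^n\Omega_{Y_i})$ on the others. Comparisons with it are made piece by piece.

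A *desingularization* is a sequence of Calabi–Yau structures $(\omega_t,\Omega_t)$ on $M_t$, with $t\to0$, such that
$$\operatorname{err}(t):=\sup_{M_t}\big(|\omega_t-\omega_t^0|+|\Omega_t-\Omega^0_t|\big)\to0 .$$

### Previous results

Chan [C1] constructed desingularizations for $n=3$ and $\lambda<-3$. In [C2] he treated $n=3$ and $\lambda=-3$ under a cohomological condition. His proofs apply Joyce's $G_2$ theorem to $S^1\times M_t$, so they are specific to dimension three. Karigiannis [K] proved a $G_2$ analogue. Hein and Sun [HS] constructed non-orbifold examples of $X$.

The gluing results available in arbitrary dimension start from a given smooth complex manifold. Arezzo and Spotti [AS] treat crepant resolutions with compactly supported Kähler classes. Hein and Sun [HS, Appendix A] treat given smoothings of nodes, building on work of Biquard–Rollin [BR] and Spotti. The most general result I know is Benabida's [B]. It covers crepant resolutions under a cohomological condition, and given polarized smoothings that are locally equivariant. It assumes that each singular germ is biholomorphic to its cone.

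Algebraic smoothing criteria for $n\ge4$ are due to Friedman–Laza [FL] and Tenie [T], for local complete intersections. For other isolated singularities, Imagi [I] obtains deformations to varieties with milder singularities. These results neither prescribe the $Y_i$ nor describe the metrics.

### New results

**Theorem A.** *Let $n\ge3$ and $\lambda<0$ be arbitrary, and suppose that*
$$\Omega_{Y_i}-\Omega_{V_i}=O(r^{-n+})\quad\text{for all } i. \tag{1}$$
*The following are equivalent.*

*(a) A desingularization exists.*

*(b) The tuples $([\omega_{Y_i}]|_{\Gamma_i})_i$ and $([\Omega_{Y_i}]|_{\Gamma_i})_i$ lie, respectively, in the images of*
$$H^2(X;\mathbb R)\to\bigoplus_iH^2(\Gamma_i;\mathbb R),\qquad H^n(X;\mathbb C)\to\bigoplus_iH^n(\Gamma_i;\mathbb C).$$

*(c) For some $C,\kappa>0$ and all small $t$, $M_t$ has a Calabi–Yau structure with $\operatorname{err}(t)\le Ct^\kappa$.*

If $\lambda<-n$, both tuples vanish, so Chan's first desingularization theorem holds in every dimension. The case $\lambda=-n$ extends his second theorem.

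Condition (1) also holds for the asymptotically conical metrics in any Kähler class on a crepant resolution of a cone [G, CH], because there $\Omega_Y=\Omega_V$ on the end. It holds for the smoothings $\sum_{j=0}^n z_j^d=1$ with $(n+1)/2\le d\le n$, where the rate of $\Omega$ is $-nd/(n+1-d)$ [CH, §5].

Thus some points can be smoothed while others receive small resolutions, which the gluing theorems above do not cover even for $n=3$. The cones need not be complete intersections, and the singular germs need not be biholomorphic to them.

To state the main tool, let $\rho>0$ be a smooth function on a Riemannian manifold, and put
$$\|T\|_k=\sum_{j\le k}\sup\rho^j|\nabla^jT|+\sup\rho^{k+1/2}[\nabla^kT]_{1/2}.$$
The Hölder seminorm is taken on balls whose radius is a small fixed multiple of $\rho$. A structure is *$K$-bounded at scale $\rho$* if
$$\operatorname{inj}\ge\rho/K,\quad |d\rho|\le K,\quad |\Omega|\ge 1/K,\quad \rho^{j+2}|\nabla^j\mathrm{Rm}|+\rho^j|\nabla^j\Omega|\le K\quad(j\le6).$$
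Each structure determines a bundle $W$ of $n$-forms, defined in §2.

**Theorem B.** *Given $n$ and $K$, there are $\varepsilon,C>0$ with the following property. Let $(\omega,\Omega)$ be a structure on a closed $2n$-manifold, $K$-bounded at scale $\rho$, with $d\omega=0$. Suppose $d(\Omega+\psi+e)=0$, where $\psi$ is a smooth section of $W$, $e$ is a smooth complex $n$-form, and*
$$\|\psi\|_3\le\varepsilon,\qquad \|e\|_*:=\|e\|_3+(\min\rho)^{-n}\|e\|_{L^2}\le\varepsilon .$$
*Then there is a structure $(\omega,\Omega')$ with $d\Omega'=0$, $\|\Omega'-\Omega\|_3\le C\|e\|_*$ and $|\Omega'|=|\Omega|$, each length being measured in its own metric. In particular $\omega$ is Kähler, and $(\omega,\Omega')$ is Calabi–Yau if $|\Omega|=1$.*

With $\psi=0$ this is the $SU(n)$ analogue of [J, Theorems 11.6.1 and 13.6.1]. As there, the constants involve no diameter or eigenvalue bound. This distinguishes it from stability near a fixed Calabi–Yau manifold, as in [ST].

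The last two results relax the decay hypotheses. On $M_t$ we take $\rho=r$ on the $X$-piece and $\rho=tr$ on the $Y_i$-pieces.

**Theorem C.** *Do not assume (1). Suppose that, for small $t$, $M_t$ has a complex structure with $H^{0,2}_{\bar\partial}=0$ and a holomorphic volume form with $\|\Omega_t-\Omega^0_t\|_3\le Ct^\kappa$ for some $\kappa>0$. If the condition on $([\omega_{Y_i}]|_{\Gamma_i})_i$ in (b) holds, then (c) holds with this complex structure.*

**Theorem D.** *If $\lambda<-n$, a desingularization exists even when $X$ has no rate of convergence. It suffices that $|\nabla^j(\omega_X-\omega_{V_i})|+|\nabla^j(\Omega_X-\Omega_{V_i})|=o(r^{-j})$ for all $j$.*

When (1) fails, I do not decide whether the complex structure required in Theorem C exists. Nor do I claim that the manifolds in Theorem A are the fibres of a flat family.

The fixed point equation in §4 is modelled on Joyce's $Spin(7)$ argument. For $SU(n)$ its solution is not obviously integrable, and the key new step, Proposition 2, shows that it is. Correcting $\Omega_X$ by a harmonic form is Chan's idea [C1, §5.4; C2]. Lemma 4 is related to the uniqueness theorem of [CH], and Lemma 7 uses a standard blow-up argument, as in [BR].

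## 2. Linear algebra

Fix a structure. Let $L=\omega\wedge\cdot$, let $\Lambda$ be its adjoint, and let $P^{a,b}$ denote the primitive $(a,b)$-forms. By Weil's formula, when $a+b+2k=n$ the complex-linear Hodge star acts on $L^kP^{a,b}$ as $(-1)^bc_n$, where $c_n=(-1)^{n(n+1)/2}i^n$.

So $S=c_n^{-1}*$ is a conformally invariant unitary involution of the complex $n$-forms. Write $E^\pm$ for its eigenspaces and $\gamma^\pm$ for the components of $\gamma$. Then
$$P^{n,0}\oplus LP^{n-2,0}\subset E^+,\qquad P^{n-1,1}\subset E^- .$$
Let $W$ be the orthogonal complement of $P^{n-1,1}$ in $E^-$. Writing $\psi_q$ for the $(n-q,q)$-component, every $\psi\in W$ satisfies
$$\psi_0=\psi_1=0,\qquad\psi_q\in E^-,\qquad \psi_2=L\sigma\ \text{ with }\sigma\in P^{n-3,1}. \tag{2}$$
For a closed $n$-form $\gamma$ we have $dS\gamma=2d\gamma^+$, and hence
$$d^*\gamma=-2c_n*d\gamma^+. \tag{3}$$

**Lemma 1.** *Let $(\omega_0,\Omega_0)$ be a structure on a vector space, with complex structure $J_0$.*

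*(i) There are smooth maps $F:E^-\to E^+$ and $\Pi:E^-\to\bigwedge^n_{\mathbb C}$, defined near $0$, with the following properties. The pair $(\omega_0,\Pi(\eta))$ is a structure in which $\Pi(\eta)$ has length $|\Omega_0|$, and $\Omega_0+\eta+F(\eta)-\Pi(\eta)$ lies in its space $W$. Moreover $dF(0)=0$, and $F(\psi)=0$ and $\Pi(\psi)=\Omega_0$ for $\psi\in W$.*

*(ii) For any pair of forms $(\omega,\Phi)$ near $(\omega_0,\Omega_0)$, there is a unique $\omega$-compatible $J$ near $J_0$ for which the $P^{n-1,1}$-component of $\Phi$ vanishes. Using this $J$, put*
$$\Omega=\Phi^{n,0},\qquad\psi=\Phi^-\in W,\qquad e=\Phi^+-\Omega .$$
*These depend smoothly on $(\omega,\Phi)$, and $\psi=e=0$ if $(\omega,\Phi)$ is a structure. For small real $(1,1)$-forms $\beta$ and small $\xi\in E^-$,*
$$|e(\omega_0+\beta,\Omega_0+\xi)|\le C|\xi|\,(|\xi|+|\beta|). \tag{4}$$

*Proof.* Choose unitary coordinates in which $\Omega_0$ is a positive multiple of $dz^1\wedge\dots\wedge dz^n$. The compatible $J$ near $J_0$ correspond to small complex symmetric matrices $T$, with $(1,0)$-forms $dz^j+\sum_k T_{jk}d\bar z^k$. Let $\Omega_T$ be the positive multiple of their product that has length $|\Omega_0|$ for $J_T$. Then
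$$\Omega_T=\Omega_0+\ell(T)+O(|T|^2),$$
where $\ell$ is an isomorphism onto $P^{n-1,1}$.

Consequently $\mathcal N=\{\Omega_T+\psi:\ T\text{ and }\psi\in W_T\text{ small}\}$ is a submanifold with tangent space $P^{n-1,1}\oplus W=E^-$ at $\Omega_0$. Write it as a graph $\{\Omega_0+\eta+F(\eta)\}$, and let $\Pi(\eta)$ be the corresponding $\Omega_T$. This proves (i).

The $P^{n-1,1}_{J_T}$-component of $\Omega_0$ is $-\ell(T)+O(|T|^2)$, so the implicit function theorem gives $J$ in (ii). By uniqueness, $\psi$ and $e$ vanish on structures, in particular at $(\omega_0+\beta,\Omega_0)$. Also $e$ vanishes on $\{\omega_0\}\times\mathcal N$, so its derivative along $E^-$ vanishes at $(\omega_0,\Omega_0)$. Taylor's formula gives (4). ∎

These constructions are equivariant under linear isomorphisms and under scaling of $\Omega_0$. They therefore apply fibrewise on manifolds. The chain rule gives the corresponding estimates for derivatives, including for (4).

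## 3. A gap theorem

**Proposition 2.** *There is $\varepsilon_n>0$ with the following property. Let $(\omega,\Omega)$ be a structure on a closed $2n$-manifold with $d\omega=0$. If $\psi$ is a smooth section of $W$ with $d(\Omega+\psi)=0$ and $|\psi|\le\varepsilon_n|\Omega|$, then $J$ is integrable and $d\Omega=0$.*

*Proof.* Constants here depend only on $n$, and $\|\cdot\|$ is the $L^2$ norm. Write $d=\mu+\partial+\bar\partial+\bar\mu$, with bidegrees $(2,-1)$, $(1,0)$, $(0,1)$, $(-1,2)$.

The operators $\mu,\bar\mu$ are algebraic derivations. For a unitary $(1,0)$-coframe $\theta^j$, put $N=(\sum_j|\bar\mu\theta^j|^2)^{1/2}$. This is a constant multiple of the length of the Nijenhuis tensor, and
$$|\mu|+|\bar\mu|\le CN,\qquad|\bar\mu\Omega|=N|\Omega|.$$

Since $d\omega=0$, the Kähler identities
$$[L,\partial]=[L,\bar\partial]=0,\qquad[\Lambda,\bar\partial]=-i\partial^*,\qquad[\Lambda,\partial]=i\bar\partial^*$$
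and their adjoints hold without integrability; see [CW]. Together with $d^2=0$ they give
$$\partial^*\bar\partial+\bar\partial\partial^*=i[\Lambda,\bar\partial^2]=-i[\Lambda,\bar\mu\partial+\partial\bar\mu], \tag{5}$$
$$\Delta_\partial-\Delta_{\bar\partial}=i[\Lambda,\partial\bar\partial+\bar\partial\partial]=-i[\Lambda,\mu\bar\mu+\bar\mu\mu]. \tag{6}$$

Put
$$H=\|N\psi\|,\qquad D^2=\sum_q\big(\|\partial\psi_q\|^2+\|\bar\partial\psi_q\|^2\big).$$
We will show that $D\le CH$. Since $*\psi_q=-c_n\psi_q$,
$$\partial^*\psi_q=c_n*\bar\partial\psi_q,\qquad\bar\partial^*\psi_q=c_n*\partial\psi_q. \tag{7}$$
By (7) and the Kähler identities, applying any of $\partial,\bar\partial,\partial^*,\bar\partial^*$ to any of $\psi_q,L\psi_q,\Lambda\psi_q$ gives a form of norm at most $CD$.

*Step 1: all terms of $D$ except $\partial\psi_2$.* Apply (5) to $\psi_q$ and pair with $\psi_{q+1}$. By (7), the left side is $2\langle\bar\partial\psi_q,\partial\psi_{q+1}\rangle$. The right side is a sum of unit multiples of
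$$\langle\bar\mu\partial\psi_q,L\psi_{q+1}\rangle,\quad\langle\bar\mu\psi_q,\partial^*L\psi_{q+1}\rangle,\quad\langle\bar\mu\partial\Lambda\psi_q,\psi_{q+1}\rangle,\quad\langle\bar\mu\Lambda\psi_q,\partial^*\psi_{q+1}\rangle .$$
Hence $|\langle\bar\partial\psi_q,\partial\psi_{q+1}\rangle|\le CHD$.

For $q\ge2$, the $(n-q,q+1)$-component of $d(\Omega+\psi)=0$ is
$$\bar\partial\psi_q+\partial\psi_{q+1}=-\mu\psi_{q+2}-\bar\mu\psi_{q-1}.$$
Taking squared norms gives
$$\|\bar\partial\psi_q\|^2+\|\partial\psi_{q+1}\|^2\le C(H^2+HD)\qquad(q\ge2). \tag{8}$$

*Step 2: the term $\partial\psi_2$.* Write $\psi_2=L\sigma$ as in (2). The $(n-1,2)$-component of the equation is
$$\bar\mu\Omega+L\partial\sigma+\mu\psi_3=0. \tag{9}$$
Differentiating $\omega\wedge\Omega=0$ gives $L\bar\mu\Omega=0$, so $L^2\partial\sigma=-L\mu\psi_3$. On $(n-1)$-forms, $L^2$ and $\Lambda$ have the same kernel. Since $\Lambda\sigma=0$,
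$$\|\bar\partial^*\sigma\|=\|\Lambda\partial\sigma\|\le C\|L^2\partial\sigma\|\le CH.$$
As $L$ is injective in degrees at most $n-1$, we also have $|\sigma|\le C|\psi|$ and $\|\bar\partial\sigma\|\le C\|\bar\partial\psi_2\|$. Now (6) and (8) give
$$\|\partial\sigma\|^2\le\|\bar\partial\sigma\|^2+\|\bar\partial^*\sigma\|^2+CH^2\le C(H^2+HD).$$

*Step 3.* The two steps give $D^2\le C(H^2+HD)$, so $D\le CH$. By (9),
$$\|N\Omega\|=\|\bar\mu\Omega\|\le D+CH\le C'H\le C'\varepsilon_n\|N\Omega\|.$$
If $C'\varepsilon_n<1$, then $N=0$. Hence $H=D=0$, so $d\psi=0$ and $d\Omega=0$. ∎

## 4. Proof of Theorem B

Let $\phi$ be a $C^{3,1/2}$ section of $E^+$, with Hodge decomposition $\phi=h+d\alpha+d^*\alpha'$. The involution $S$ preserves harmonic forms and exchanges exact and coexact forms. So $Sh=h$ and $Sd\alpha=d^*\alpha'$. The closed form $\theta=h+2d\alpha$ therefore satisfies
$$\theta^+=\phi,\qquad\theta^-=d\alpha-d^*\alpha'=:\mathcal B\phi,\qquad\|\mathcal B\phi\|_{L^2}\le\|\phi\|_{L^2}.$$
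By (3) and interior Schauder estimates for $d+d^*$ on balls of radius comparable to $\rho$,
$$\|\theta\|_3\le C\big(\|\phi\|_3+(\min\rho)^{-n}\|\theta\|_{L^2}\big).$$
Hence $\|\mathcal B\phi\|_*\le C\|\phi\|_*$ with $C=C(n,K)$.

Since $dF(0)=0$, sections of $E^-$ with small $\|\cdot\|_3$ satisfy
$$\|F(\eta)-F(\eta')\|_*\le C(\|\eta\|_3+\|\eta'\|_3)\|\eta-\eta'\|_* .$$
Also $F(\psi)=0$. For small $\varepsilon$, the map
$$\phi\longmapsto-e^++F(\psi+e^-+\mathcal B\phi)$$
is therefore a contraction of a ball $\{\|\phi\|_*\le C\|e\|_*\}$.

Let $\phi$ be its fixed point and put $\eta=\psi+e^-+\mathcal B\phi$. Then
$$\Omega+\eta+F(\eta)=\Omega+\psi+e+\theta$$
is closed. The operator $d$ on $E^-$ has injective symbol: if $\zeta\wedge\eta=0$ for a real covector $\zeta\neq0$, applying $*$ gives $\iota_{\zeta}\eta=0$, so $\eta=0$. As $dF$ is small, $d(\Omega+\eta+F(\eta))=0$ is an overdetermined elliptic system for $\eta$. Thus $\eta$ is smooth.

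Put $\Omega'=\Pi(\eta)$. By Lemma 1(i), the closed form above equals $\Omega'+\psi'$, where $\psi'$ is a section of the bundle $W$ of $(\omega,\Omega')$ and $|\psi'|\le C\varepsilon|\Omega'|$. Proposition 2 gives $d\Omega'=0$. Finally $|\Omega'|=|\Omega|$, and
$$\|\Omega'-\Omega\|_3=\|\Pi(\eta)-\Pi(\psi)\|_3\le C\|e\|_*.\qquad∎$$

## 5. Analysis on cones

We now often drop the index $i$. A $k$-form on $V$ is *homogeneous of rate $s$* if dilation by $c$ multiplies it by $c^{s+k}$. Call $s$ *$k$-critical* if some nonzero such form is closed and coclosed. A *better* rate means a smaller one at $r=\infty$ and a larger one at $r=0$.

We use the following standard facts. The first three come from separation of variables and Lockhart–McOwen theory [LM]; see also [CH, §2] for (F3).

**(F1)** Up to an invertible algebraic factor, $d+d^*$ on $V$ is $\nabla_r+r^{-1}\mathcal D$, with $\mathcal D$ self-adjoint and elliptic on $\Gamma$. So its solutions are sums of homogeneous solutions, which are orthogonal on each cross-section. The rates are real and discrete, and there are no logarithmic terms.

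**(F2)** Let $\eta=O(r^a)$ be a closed $k$-form on an end of $X$, $Y$ or $V$, with $d^*\eta=O(r^{b-1})$. Let $c$ be at least as good as $a$ and strictly worse than $b$. Suppose the closed interval between $a$ and $c$ contains no $k$-critical rate except possibly $c$. Then $\eta=\eta_c+O(r^{c'})$. Here $c'$ is strictly better than $c$, and $\eta_c$ is a closed and coclosed $k$-form on $V$, homogeneous of rate $c$ and possibly zero.

**(F3)** For $a\in(-1,0)$ outside a discrete set, every function $f=O(r^a)$ on $Y$ equals $\Delta u$ for some $u=O(r^{a+2})$.

**(F4)** By radial integration, a closed $k$-form $O(r^a)$ on an end has a primitive $O(r^{a+1})$ if $a$ is strictly better than $-k$. The same holds at infinity for exact forms with $a>-k$.

**(F5)** Let $2-2n<\tau<0$. For each $(p,0)$-form $f$ that is $O(r^{\tau-2})$ on all of $V$, there is a unique $(p,0)$-form $Gf=O(r^\tau)$ with $\Delta_\partial Gf=f$. It does not depend on the admissible $\tau$.

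For (F5), Ricci-flatness gives $2\Delta_\partial=\nabla^*\nabla$ on $(p,0)$-forms. Existence follows by exhaustion, using Kato's inequality and the strictly superharmonic barrier $r^\tau$. Uniqueness and independence of $\tau$ follow by comparison with small multiples of $1+r^{2-2n}$.

The link has $\mathrm{Ric}=(2n-2)g_\Gamma$. By the Bochner formula, $H^1(\Gamma;\mathbb R)=0$, and the Hodge Laplacian on coclosed 1-forms is at least $4n-4$.

**Lemma 3.** *The only possible 2-critical rate in $(-2n,0)$ is $-2$. The corresponding forms are the pullbacks of harmonic 2-forms on $\Gamma$, and they have type $(1,1)$.*

*Proof.* The form $r^{s+2}(\frac{dr}r\wedge a+b)$ is closed and coclosed exactly when, on $\Gamma$,
$$da=(s+2)b,\qquad db=0,\qquad d^*a=0,\qquad d^*b=(s+2n-2)a .$$
If $a\ne0$, then $(s+2)(s+2n-2)\ge4n-4$, that is, $s(s+2n)\ge0$. If $a=0$ and $b\ne0$, then $s=-2$ and $b$ is harmonic. Its $(2,0)$-part is then harmonic on $V$ and $O(r^{-2})$, so it vanishes by (F5). The $(0,2)$-part vanishes by conjugation. ∎

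**Lemma 4.** *Let $0<\epsilon<1$. An exact coclosed 2-form $\eta$ on $V$, $X$ or $Y$ with $|\eta|\le Cr^{-\epsilon}$ is zero.*

*Proof.* Interior estimates give $\eta=O(r^{-\epsilon})$. On $V$, (F1) forces $\eta$ to be homogeneous of rate $-\epsilon$, so $\eta=0$ by Lemma 3.

On $Y$, (F2) gives $\eta=\eta_{-2}+O(r^{-2-\delta})$. The harmonic form $\eta_{-2}$ has zero periods, so it vanishes. A second application of (F2) gives $\eta=O(r^{-n-1})$.

By (F4), $\eta$ has a primitive $O(r^{-n})$ on the end of $Y$, or $O(r^{1-\epsilon})$ on the ends of $X$. Since $H^1(\Gamma;\mathbb R)=0$, a global primitive $\alpha$ can be chosen to agree with these far out on the ends. The boundary terms in the integration by parts tend to zero, so $\int|\eta|^2=\int\langle\alpha,d^*\eta\rangle=0$. ∎

Write $\eta''$ for the $(2,0)+(0,2)$-part of a real 2-form. For any Hermitian form $\omega$, Weil's formula gives
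$$*\eta=(2\eta''-\eta)\wedge\frac{\omega^{n-2}}{(n-2)!}+(\Lambda\eta)\frac{\omega^{n-1}}{(n-1)!}. \tag{10}$$

## 6. Normal forms

Let $\beta$ and $\alpha$ be the harmonic representatives of $[\omega_Y]|_\Gamma$ and $[\Omega_Y]|_\Gamma$, pulled back to $V$. Put $\xi=\alpha-S\alpha$. The forms $\beta$ and $\xi$ are closed and dilation invariant. Except in the proof of Theorem D, we increase $\lambda$ if necessary so that it is an admissible value of $a$ in (F3).

**Lemma 5.** *Assume (1). After changing the identification of the end of $Y$ by the time-one flow of a vector field $O(r^{1-n+})$, there are $\delta>0$ and a real function $u=O(r^{2+\lambda})$ such that*
$$\Omega_Y=\Omega_V+\xi+O(r^{-n-\delta}),\qquad\omega_Y=\omega_V+\beta+i\partial\bar\partial_Yu+O(r^{-n-\delta}).$$
*Here $\partial\bar\partial_Y$ refers to the complex structure of $Y$.*

*Proof.* *The volume form.* In this part all types and operators refer to $V$. Let $\gamma=\Omega_Y-\Omega_V$. Since $\Omega_Y$ is decomposable, $\gamma_q=O(r^{-2n+})$ for $q\ge2$.

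Let $p=\gamma_0$ and $v=\Lambda\gamma_1$, cut off so that they are defined on $V$ and vanish for small $r$. They have types $(n,0)$ and $(n-2,0)$. Using $[\Lambda,[\Lambda,\bar\partial]]=0$, $\Lambda^2\gamma_1=0$ and $d\gamma=0$, we find for large $r$ that
$$\partial^*v=i\Lambda\bar\partial\Lambda\gamma_1=\tfrac i2\Lambda^2\bar\partial\gamma_1=-\tfrac i2\Lambda^2\partial\gamma_2=O(r^{-2n}).$$

Using (F5), define the $(n-1,0)$-form
$$w=-\partial^*Gp-i\partial Gv=O(r^{1-n+}).$$
By uniqueness in (F5), $\partial^*Gv=G\partial^*v=O(r^{2-2n+})$ at infinity. Therefore
$$\partial w=-p,\qquad\Lambda\bar\partial w=-i\partial^*w=-\partial^*\partial Gv=-v+O(r^{1-2n+}).$$

Let $Z$ be the real vector field with $\iota_Z\Omega_V=w$. Its time-one flow replaces $\gamma$ by $\gamma+dw+O(r^{-2n+})$ and preserves the estimate $\omega_Y-\omega_V=O(r^\lambda)$. Since $n\ge3$, all components of the new $\gamma$ outside $P^{n-1,1}$ are $O(r^{-n-1})$. By (3), $d^*\gamma=O(r^{-n-2})$.

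Now (F2) gives $\gamma=\xi'+O(r^{-n-\delta})$ for some $\delta\in(0,1)$. Here $\xi'$ is a closed, coclosed, dilation invariant section of $P^{n-1,1}$. By conformal invariance it is a translation invariant harmonic form on the cylinder $\mathbb R\times\Gamma$. So $\xi'=\alpha'+\frac{dr}r\wedge\alpha''$ with $\alpha',\alpha''$ harmonic on $\Gamma$. Since $\Omega_V$ is exact, comparing periods gives $\alpha'=\alpha$. Then $S\xi'=-\xi'$ gives $\xi'=\xi$.

*The Kähler form.* Now all types and operators refer to $Y$. As $\xi$ is primitive on $V$, we have $\omega_V\wedge\Omega_Y=O(r^{-n-\delta})$, and hence $\omega_V''=O(r^{-n-\delta})$. By Lemma 3, $\beta''=O(r^{-n-2})$. So the exact form $\theta=\omega_Y-\omega_V-\beta=O(r^\lambda)$ has $\theta''=O(r^{-n-\delta})$.

By (F3), choose $u=O(r^{2+\lambda})$ such that $\eta=\theta-i\partial\bar\partial u$ has $\Lambda\eta=0$ for large $r$. By (10), $d^*\eta=O(r^{-n-\delta-1})$. Apply (F2) and Lemma 3, first with $c=-2$, where the leading term vanishes by exactness, and then with $c=-n-\delta/2$. This gives $\eta=O(r^{-n-\delta/2})$. Replace $\delta$ by $\delta/2$. ∎

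**Lemma 6.** *Assume (b). Then $X$ carries a closed real $(1,1)$-form $\beta_X$ and a closed section $\xi_X$ of $E^-$ such that, for some $\delta>0$, on each end*
$$\beta_X=\beta_i+O(r^{-2+\delta}),\qquad\xi_X=\xi_i+O(r^{-n+\delta}).$$

*Proof.* Choose a closed real form $\beta_0$ equal to $\beta_i$ near the $i$-th singular point. It lies in $L^2$, since $n\ge3$. Subtract its $L^2$ projection onto the closure of $dC_c^\infty(T^*X)$. The result $\hat\beta$ is smooth, closed and coclosed. Pairing with compactly supported closed forms shows that it is cohomologous to $\beta_0$.

Interior estimates give $\hat\beta=O(r^{-n})$. By (F2), Lemma 3 and comparison of periods, $\hat\beta=\beta_i+O(r^{-2+\delta})$, where we take $\delta\le\nu$. The form $\hat\beta''$ is therefore harmonic and $O(r^{-2+\delta})$. Integrating $\langle\Delta\hat\beta'',\hat\beta''\rangle$ by parts produces boundary terms $O(r^{2n-6+2\delta})$, which tend to zero. So $\hat\beta''$ is closed, and we take $\beta_X=\hat\beta-\hat\beta''$.

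The metric $r^{-2}g_X$ is exponentially asymptotically cylindrical. On such a manifold, every de Rham class has a closed and coclosed representative that converges exponentially, with all derivatives, to the pullback of a harmonic form on the cross-section [N, §5, Theorem 5.9].

Apply this to a class restricting to $([\alpha_i])_i$. We obtain an $n$-form $h=\alpha_i+O(r^{-n+\delta})$. By conformal invariance of $S$, it satisfies $dh=dSh=0$. Take $\xi_X=h-Sh$. ∎

## 7. The Ricci-flat correction

From now on we multiply lengths on $M_t$ by $t^{-1}$, rescaling forms and $\rho$ accordingly. The norms $\|\cdot\|_k$ are unchanged. The reference structure becomes $(\omega_Y,\Omega_Y)$ and $(t^{-2}\omega_X,t^{-n}\Omega_X)$ on the respective pieces, and $C^{-1}\le\rho\le Ct^{-1}$.

On each neck $r_1<r<r_0/t$ we use the radius $r=\rho$ of $Y$. There the rescaled structure of $X$ is $(\omega_V,\Omega_V)+O((tr)^\nu)$. Constants are independent of $t$.

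**Lemma 7.** *Let $g_t$ be Riemannian metrics on $M_t$ whose difference from the reference metric tends to zero in $\|\cdot\|_2$. Let $0<\epsilon<1$. For small $t$, every exact 2-form $\eta$ satisfies*
$$\|\eta\|_2\le Ct^{-\epsilon}\|\rho\,d^*\eta\|_1 .$$

*Proof.* It suffices to prove $\|\rho^\epsilon\eta\|_2\le C\|\rho^{1+\epsilon}d^*\eta\|_1$. By Schauder estimates for $d+d^*$, it suffices to bound $\sup\rho^\epsilon|\eta|$ by the right side.

If this fails, there are $t_k\to0$ and exact forms $\eta_k$ with $\|\rho^{1+\epsilon}d^*\eta_k\|_1\to0$ and $\sup\rho^\epsilon|\eta_k|=1$, attained at points $p_k$. Rescale the metric by $\rho(p_k)^{-2}$ and normalize so that $|\eta_k(p_k)|=1$.

Along a subsequence, the manifolds converge on compact sets to a rescaling of one of the following:

* some $Y_i$, if $\rho(p_k)$ is bounded;
* $X$, if $t_k\rho(p_k)$ is bounded away from zero;
* some $V_i$, otherwise.

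By interior estimates, the forms subconverge in $C^1_{\rm loc}$ to a nonzero closed and coclosed form bounded by $Cr^{-\epsilon}$. Its periods vanish, so it is exact. This contradicts Lemma 4. ∎

**Proposition 8.** *For small $t$, let $\Omega$ be a holomorphic volume form for a complex structure on $M_t$, and let $\omega$ be a closed real 2-form. Suppose that*
$$\|\omega-\omega_t^0\|_3+\|\Omega-\Omega^0_t\|_3\le Ct^\kappa,\qquad0<\kappa<1,$$
*and that $[\omega]$ contains a real $(1,1)$-form. Then $[\omega]$ contains a Kähler form $\tilde\omega$ such that $\|\tilde\omega-\omega\|_2\le Ct^{\kappa/2}$ and $|\Omega|_{\tilde\omega}$ is constant. Thus $(\tilde\omega,\Omega/|\Omega|_{\tilde\omega})$ is Calabi–Yau, with $\operatorname{err}(t)\le Ct^{\kappa/2}$.*

*Proof.* Put $\epsilon=\kappa/4$. We have $\|\omega''\|_3\le Ct^\kappa$. So $\omega^{1,1}$ is a Hermitian form with $\|\rho\,d\omega^{1,1}\|_2\le Ct^\kappa$. For this metric, (10) shows that closed real 2-forms satisfy
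$$\|\rho\,d^*\eta\|_1\le C\big(\|\eta''\|_2+\|\rho\,d\Lambda\eta\|_1+t^\kappa\|\eta\|_2\big).$$
Apply Lemma 7 and absorb the last term. For exact $\eta$ this gives
$$\|\eta\|_2\le Ct^{-\epsilon}\big(\|\eta''\|_2+\|\rho\,d\Lambda\eta\|_1\big). \tag{11}$$

Choose an exact $\eta$ such that $\omega+\eta$ has type $(1,1)$. The operator $u\mapsto\Lambda i\partial\bar\partial u$ has index zero. By the maximum principle, its kernel consists of the constants and its image contains no nonzero constant. So, after adding some $i\partial\bar\partial u$ to $\eta$, we may assume that $\Lambda\eta$ is constant. Since $\eta''=-\omega''$, (11) gives $\|\eta\|_2\le Ct^{\kappa-\epsilon}$. Hence $\omega_1=\omega+\eta$ is Kähler, and (11) also holds for $\omega_1$.

Let $1+f$ be $|\Omega|^2_{\omega_1}$ divided by its mean. Then $f$ has mean zero and $\|f\|_2\le Ct^{\kappa-\epsilon}$. For $\zeta=i\partial\bar\partial u$, write the equation $(\omega_1+\zeta)^n=(1+f)\omega_1^n$ as
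$$\Lambda\zeta=f-Q(\zeta),$$
where $Q$ collects the terms of degree at least two. By Stokes' theorem $Q(\zeta)$ has mean zero. For small arguments,
$$\|Q(\zeta)-Q(\zeta')\|_2\le C(\|\zeta\|_2+\|\zeta'\|_2)\|\zeta-\zeta'\|_2.$$

The map $\Lambda$ is a bijection from $i\partial\bar\partial$-exact forms to functions of mean zero, and by (11) its inverse has norm at most $Ct^{-\epsilon}$. So $\zeta\mapsto\Lambda^{-1}(f-Q(\zeta))$ is a contraction of a ball of radius $Ct^{\kappa-2\epsilon}=Ct^{\kappa/2}$. The fixed point is smooth by elliptic regularity. Take $\tilde\omega=\omega_1+\zeta$. ∎

For $R\gg1$, let $h=h_0(r/R)$, where $h_0$ is a fixed smooth function equal to $1$ on $(0,1]$ and to $0$ on $[2,\infty)$.

**Proof of Theorem C.** Let $\beta_0$ be a closed real form on $X$ equal to $\beta_i$ near each singular point. By (F4), for $r$ comparable to $t^{-1/2}$,
$$\omega_Y=\omega_V+\beta+dA,\qquad t^{-2}\omega_X+\beta_0=\omega_V+\beta+dA',$$
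with $A=O(r^{1+\lambda})$ and $A'=O(r(tr)^\nu)$.

Take $R=t^{-1/2}$ and join these two forms by $\omega_V+\beta+d(hA+(1-h)A')$. This gives a closed form $\omega$ on $M_t$ for which $\|\omega-\omega^0_t\|_3$ is bounded by a positive power of $t$.

The form $\omega^{0,2}$ is $\bar\partial$-closed, so it equals $\bar\partial a$ for some $(0,1)$-form $a$. Then $\omega-d(a+\bar a)$ has type $(1,1)$, and Proposition 8 applies. ∎

## 8. Proofs of Theorems A and D

**Proof of Theorem A.** Clearly (c) implies (a).

*(a) implies (b).* The $X$-piece of $M_t$ is a deformation retract of $X$. So the restrictions of the rescaled classes $[\omega_t]$ and $[\Omega_t]$ to the links lie in the images in (b). Computing on a fixed cross-section of each $Y_i$ shows that they converge to the two tuples in (b). The images are finite-dimensional subspaces, hence closed.

*(b) implies (c).* We may use the identifications given by Lemma 5. Indeed, cutting off the vector field so that it is supported where $r\ge t^{-1/2}/4$ gives a diffeomorphism between the two versions of $M_t$. It changes the reference structure by $O(t)$.

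Choose $\delta\le\min(\nu,1)$ that works in Lemmas 5 and 6. By (F4), on each neck
$$\omega_Y=\omega_V+\beta+i\partial\bar\partial_Yu+dA,\qquad\Omega_Y=\Omega_V+\xi+dB,$$
$$t^{-2}\omega_X+\beta_X=\omega_V+\beta+dA',\qquad t^{-n}\Omega_X+\xi_X=\Omega_V+\xi+dB',$$
where $A,B=O(r^{1-n-\delta})$ and $A',B'=O(r(tr)^\delta)$.

Put $R=t^{-\delta/(n+2\delta)}$. Then $(tR)^\delta=R^{-n-\delta}$ and $1\ll R\ll t^{-1/2}$. On the necks define
$$\begin{aligned}\omega&=\omega_V+\beta+i\partial\bar\partial_Y(hu)+d\big(hA+(1-h)A'\big),\\ \Phi&=\Omega_V+\xi+d\big(hB+(1-h)B'\big).\end{aligned} \tag{12}$$
These extend to closed forms on $M_t$. They equal $(\omega_Y,\Omega_Y)$ where $\rho\le R$, and $(t^{-2}\omega_X+\beta_X,\ t^{-n}\Omega_X+\xi_X)$ where $\rho\ge2R$. They differ from the reference structure by $O(R^\lambda)$ in every norm $\|\cdot\|_k$.

Write $\Phi=\Omega+\psi+e$ as in Lemma 1(ii). By local uniqueness this decomposition is globally defined and smooth. The structure $(\omega,\Omega)$ is $K$-bounded at scale $\rho$ with $K$ independent of $t$, and $\|\psi\|_3=O(R^\lambda)$. We estimate $e$, with its derivatives, in three regions.

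* Where $\rho\le R$, we have $e=0$.
* Where $R\le\rho\le2R$, the pair $\big(\omega_Y+i\partial\bar\partial_Y((h-1)u),\ \Omega_Y\big)$ is a structure. The pair $(\omega,\Phi)$ differs from it by
$$\big(d((1-h)(A'-A)),\ d((1-h)(B'-B))\big)=O(R^{-n-\delta}).$$
Hence $e=O(R^{-n-\delta})$. This region has volume $O(R^{2n})$.
* Where $\rho\ge2R$, use the rescaled structure of $X$. The form $\beta_X=O(\rho^{-2})$ has type $(1,1)$, and $\xi_X=O(\rho^{-n})$ lies in $E^-$. By (4), $e=O(\rho^{-n-2})$. Its squared $L^2$ norm on this region is at most $C\int_R^\infty r^{-5}dr+Ct^4\le CR^{-4}$.

Since $\min\rho\ge C^{-1}$, we conclude that $\|e\|_*\le CR^{-\delta}$.

Theorem B now gives a complex structure for which $\omega$ is Kähler, and a holomorphic volume form $\Omega'$ with $\|\Omega'-\Omega\|_3\le CR^{-\delta}$. The pair $(\omega,\Omega')$ satisfies the hypotheses of Proposition 8 for some $\kappa>0$. This proves (c). ∎

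**Proof of Theorem D.** Since $\lambda<-n$, radial integration gives the four decompositions preceding (12) with $\beta$, $\xi$, $u$, $\beta_X$ and $\xi_X$ all zero, and with $A,B=O(r^{1+\lambda})$. For fixed $R$, the forms $A',B'$ tend to zero with all derivatives on $\{R\le r\le2R\}$ as $t\to0$.

Define $(\omega,\Phi)$ by (12). It is Calabi–Yau outside these annuli. Take $J$ from Lemma 1(ii), and put
$$\Omega=\Phi^{n,0}/|\Phi^{n,0}|,\qquad\psi=0,\qquad e=\Phi-\Omega .$$
Then $e$ is supported in the annuli, and
$$\limsup_{t\to0}\|e\|_*\le CR^{n+\lambda}.$$
For large $R$ and $t<t_0(R)$, the structure $(\omega,\Omega)$ is $K$-bounded at scale $\rho$, with $K$ independent of $R$ and $t$.

Theorem B gives Calabi–Yau structures $(\omega,\Omega')$ with $\limsup_{t\to0}\operatorname{err}(t)\le CR^{n+\lambda}$. Letting $R\to\infty$ sufficiently slowly as $t\to0$ gives a desingularization. ∎
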